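\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{observation}[theorem]{Observation}
\theoremstyle{definition}
\newtheorem{defin}[theorem]{Definition}

\newcommand{\prob}{\textsc{$k$-DPP}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cost}{\mathrm{cost}}
\newcommand{\dist}{\mathrm{dist}}

\title{The planar directed $k$-Vertex-Disjoint Paths problem\\ has parameter dependence $2^{\Theta(k^2)}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Cygan, Marx, Pilipczuk, and Pilipczuk showed that $k$ vertex-disjoint paths with prescribed ends can be found in a planar directed graph in time $2^{2^{O(k^2)}}\cdot n^{O(1)}$. We give a deterministic algorithm with running time $2^{O(k^2)}\cdot n^{O(1)}$. We also prove that this dependence on $k$ is optimal: unless the Exponential Time Hypothesis fails, no algorithm runs in time $2^{o(k^2)}\cdot n^{O(1)}$.
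\end{abstract}

\tableofcontents

\section{Introduction}

We study the following routing problem in planar directed graphs.

\begin{center}
\fbox{\parbox{0.82\linewidth}{
$k$-Vertex-Disjoint Paths (\prob)

\smallskip
\textbf{Input:} A directed graph $G$ with sources $s_1,\dots,s_k$ and sinks $t_1,\dots,t_k$.

\textbf{Task:} Find a directed path from $s_i$ to $t_i$ for each $i$, no two of them sharing a vertex, or report that this is impossible.}}
\end{center}

The undirected problem is fixed-parameter tractable by a theorem of Robertson and Seymour~\cite{RS}, whereas the directed problem is NP-hard already for $k=2$~\cite{FHW}. Planarity helps. Schrijver~\cite{Sch} solved the planar directed case in time $n^{O(k)}$, and Cygan, Marx, Pilipczuk, and Pilipczuk proved that it is fixed-parameter tractable.

\begin{theorem}[Cygan et al.~\cite{CMPP}]
On planar directed graphs, \prob{} has an algorithm with running time $2^{2^{O(k^2)}}\cdot n^{O(1)}$.
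\end{theorem}

To our knowledge this bound has not been improved; see~\cite{BM} for a recent account. Faster algorithms are known in special cases. For undirected planar graphs, Lokshtanov, Misra, Pilipczuk, Saurabh, and Zehavi~\cite{LMPSZ} achieved time $2^{O(k^2)}\cdot n^{O(1)}$. The dependence on $n$ was then made linear~\cite{COO}, also on surfaces~\cite{COW}. For planar acyclic digraphs, Pilipczuk, Stamoulis, and W\l odarczyk~\cite{PSW} achieved time $2^{O(k\log k)}\cdot n^{O(1)}$. The best lower bound we are aware of excludes time $2^{o(\sqrt k)}\cdot n^{O(1)}$ under the Exponential Time Hypothesis (ETH); it follows from the work of Baste and Sau~\cite{BS}. We close the gap for planar directed graphs.

\begin{theorem}\label{th:main}
On planar directed graphs, \prob{} has a deterministic algorithm with running time $2^{O(k^2)}\cdot n^{O(1)}$.
\end{theorem}

\begin{theorem}\label{th:lower}
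Unless the ETH fails, \prob{} on planar directed graphs has no algorithm with running time $2^{o(k^2)}\cdot n^{O(1)}$, or even $2^{o(k^2)}\cdot n^{o(k)}$.
\end{theorem}

Thus the directed problem has the parameter dependence of the best known undirected algorithms, and under the ETH it is strictly harder than its acyclic case.

Like the algorithms of~\cite{CMPP,LMPSZ,COO,PSW}, ours lists candidates for the topological type of a solution and tests each with Schrijver's algorithm. From~\cite{CMPP} we take the notions of alternating cycles, bundles, spirals, ring passages and ring visitors, in adapted forms. From~\cite{LMPSZ,COO} we take the plan of describing a type by $O(k)$ numbers measured along a tree. The main steps are the following.
\begin{itemize}
\item \textbf{Cleaning a ring.} We use the rerouting argument of Adler et al.~\cite{AKKLST} to remove a fixed fraction of the unwanted subpaths at a time. This needs $O(4^k\log n)$ alternating cycles. The rule of~\cite{CMPP} needs $2^{O(k^2)}$, which is too many for our purposes (Section~\ref{sec:irr}).
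\item \textbf{Decomposition.} We split the graph, without branching, into long tubes and a remainder in which the terminals are joined by few bundles (Section~\ref{sec:decomp}).
\item \textbf{Spirals from a flow.} A minimum-cost flow, which ignores the pairing of the terminals, has nearly the same spirals as a cheapest solution. Hence spirals need not be guessed (Section~\ref{sec:spirals}).
\item \textbf{Adding up the estimates.} Each of the $O(k)$ numbers is a distance in a tree. We compute it from local information up to an additive error of $2^{O(k)}\log^{O(1)}n$ (Section~\ref{sec:guess}).
\item \textbf{The lower bound.} The folding pattern of Adler and Krause~\cite{AK} forces exponentially many parallel strands; strands of this kind were also exploited by W\l odarczyk and Zehavi~\cite{WZ}. One more path can store $\Omega(k)$ bits in its position among the strands, and one-way arcs can read these bits (Section~\ref{sec:lower}).
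\end{itemize}

The reduction relies on directions, so the optimal dependence on $k$ for undirected planar graphs remains open. We make no attempt to optimize the polynomial factor.

\section{Overview of the algorithm}

This section is informal, and nothing later depends on it.

The topological type of a solution is determined by $4k$ integers, its \emph{coordinates}. They count how often the solution must cross certain loops. We predict the coordinates of some solution up to an additive error $D^{O(1)}$, where $D=O(4^k\log n)$. This leaves $D^{O(k)}$ types to test. The factor $\log n$ is harmless, because $(\log n)^{O(k)}\le 2^{O(k^2)}\cdot n$.

A breadth-first search in the dual graph produces layers bounded by directed cycles of alternating orientation. A long run of layers with no terminal is a \emph{tube}. A suitably minimal solution passes through the middle of a tube fewer than $2^k$ times and does not enter it otherwise. Outside the middles of the tubes, we join the terminals by a \emph{skeleton}. It consists of $D^{O(1)}$ dual paths, each of which either crosses all its arcs in the same direction or is crossed at most twice by any solution.

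A coordinate can be large for two reasons. First, the solution may cross one path of the skeleton many times. It then forms spirals. We make every crossing with such a path cost one. A spiral of a cheapest solution cannot be traversed much faster by any flow, and the same holds with the roles reversed. So the spirals can be read from a minimum-cost flow. Second, the solution may wind many times inside a tube. Here we guess the directions of the passages, compute one way of routing them, and reroute the solution so that it winds about equally often.

Every loop now splits into short steps and steps that run a known distance along a spiral or a tube. Long steps may cancel each other. Whether they do depends only on the fundamental group of the punctured sphere, so the coordinates can be estimated without knowing the solution.

\section{Irrelevant arc rule}\label{sec:irr}

\subsection{Framework}

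Let $n$ be the total number of vertices and arcs. We delete loops and replace each terminal by a new vertex of degree one, attached to the old one by an arc. Weakly connected components can be treated separately, so we assume that $G$ is connected. We fix a drawing of $G$ on the sphere. Each terminal lies in a single face, and we choose one such face as the \emph{root face}.

Unless stated otherwise, curves avoid vertices and cross arcs transversally. A crossing is \emph{positive} if the curve passes from the left of the arc to its right. Walks in the dual graph $G^*$ are regarded as curves.

A \emph{linkage} is a set of $k$ vertex-disjoint directed paths from the sources to the sinks. Its \emph{pattern} is the bijection between sources and sinks that it realizes. A \emph{solution} is a linkage with the required pattern. Put
\[
K=2^k,\qquad D=K\bigl(\lceil 2K\ln n\rceil+1\bigr).
\]
A number is \emph{small} if its absolute value is at most $D^{c}$ for an absolute constant $c$. We write $x\approx y$ if $x-y$ is small. In each use the constant can be read off from the proof, and the algorithm works with these explicit bounds.

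\begin{defin}
Pairwise vertex-disjoint directed cycles $C_1,\dots,C_r$ form an \emph{alternating sequence} if each separates its predecessor from its successor, and the side of $C_i$ that faces away from the earlier cycles and towards the later ones is alternately its left and its right. Points strictly on this side are \emph{beyond} $C_i$. Points strictly on the other side are \emph{before} $C_i$.
\end{defin}

\begin{defin}
A \emph{ring} is a closed annulus $A$ that contains no terminal. Its boundary curves are $\partial_0A$ and $\partial_1A$. For a linkage $L$, a component of $L\cap A$ is a \emph{passage} if it joins the two boundary curves, and a \emph{visitor} otherwise. The ring is \emph{clean} for $L$ if there are no visitors.
\end{defin}

Let $\Cc$ be a family of vertex-disjoint directed cycles. A linkage $L$ is \emph{$\Cc$-rigid} if it is the only linkage with its pattern in $L\cup\Cc$.

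\begin{observation}\label{obs:rigid}
Suppose that no linkage with the pattern of $L$ has its set of arcs outside $\Cc$ properly contained in that of $L$. Then $L$ is $\Cc$-rigid.
\end{observation}
\begin{proof}
A linkage $L'\subseteq L\cup\Cc$ with the same pattern uses every arc of $L$ outside $\Cc$. Suppose that $L'$ visits the tail of an arc $e$ of $L$. If $e$ is outside $\Cc$, then $L'$ uses $e$. Otherwise $e$ is the only arc of $L\cup \Cc$ leaving that vertex, and again $L'$ uses it. So $L'$ follows $L$ from every source.
\end{proof}

\subsection{Rerouting in a band}

We need the sufficiency part of a theorem on paths in a disc. Let $J$ be a digraph drawn in a closed disc $\Delta$. Let $(p_j,q_j)$ be pairs of vertices on $\partial\Delta$, all distinct, such that no two pairs interlace. A \emph{cross-cut} is a curve in $\Delta$ that meets $\partial\Delta$ exactly in its two endpoints, meets $J$ only in vertices, and avoids all $p_j$ and $q_j$. The pairs that it separates have a natural order along it.

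\begin{theorem}[Ding, Schrijver, and Seymour~\cite{DSS}]\label{th:dss}
Suppose that every cross-cut, separating the pairs $j_1,\dots,j_h$ in this order, contains distinct vertices $v_1,\dots,v_h$ in this order such that some arc enters $v_i$ from the side of $p_{j_i}$ and some arc leaves $v_i$ to the side of $q_{j_i}$. Then $J$ has vertex-disjoint directed paths from $p_j$ to $q_j$ for all $j$.
\end{theorem}

A \emph{band} for a linkage $L$ is a closed disc $\Delta$ without terminals, with two disjoint boundary intervals called its \emph{ends}, such that every component of $L\cap\Delta$ runs across $\Delta$ from one end to the other. These components are its \emph{strands}. The band \emph{spans $\ell$ cycles} of an alternating sequence if, for some $i$, every curve in $\Delta$ joining the ends has a point before $C_{i+1}$ and a point beyond $C_{i+\ell}$.

The next lemma is the argument of Adler et al.~\cite{AKKLST}, made directed as in~\cite{CMPP}. We include the proof because we need this exact form.

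\begin{lemma}\label{lem:band}
Let $L$ be $\Cc$-rigid, and fix an alternating sequence contained in $\Cc$.
\begin{enumerate}
\item If a band has $\ell>0$ strands and each path of $L$ contains an even number of them, then the band does not span $\ell$ cycles.
\item A band with $K$ strands does not span $K$ cycles.
\end{enumerate}
\end{lemma}
\begin{proof}
For the first claim, suppose that such a band $\Delta$ spans $\ell$ cycles. Picture it as a rectangle with horizontal strands. On each path of $L$, pair the first strand with the second, the third with the fourth, and so on. For a pair $\sigma,\sigma'$, the subpath from the last point of $\sigma$ to the first point of $\sigma'$ runs outside $\Delta$. These subpaths are disjoint, so their pairs of endpoints do not interlace. Reflecting the rectangle exchanges the two endpoints of every strand. Hence the $\ell/2$ pairs
\[
(\text{first point of }\sigma,\ \text{last point of }\sigma')
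\]
do not interlace either. We check the condition of Theorem~\ref{th:dss} for these pairs in $J=(L\cup\Cc)\cap\Delta$, with arcs subdivided at $\partial\Delta$.

A cross-cut that joins the two ends of the band crosses $\ell$ cycles in order, in alternating directions. Every sequence of $\ell/2$ directions is a subsequence of this one, so the condition holds.

Any other cross-cut has no endpoint on one of the ends, say the right one. It then cuts off the left endpoints of some consecutive strands and no right endpoint. It crosses these strands in order. Each separated pair has exactly one of the cut-off points, and the strand through that point has the required direction. So the condition holds again.

For each pair, replace the subpath from the first point of $\sigma$ to the last point of $\sigma'$ by the path given by Theorem~\ref{th:dss}. The result is a linkage in $L\cup\Cc$ with the same pattern. It meets $\partial\Delta$ in $\ell$ points instead of $2\ell$, contradicting rigidity.

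For the second claim, record for $i=0,\dots,K$ the parity of the number of strands of each path among the top $i$ strands. Two of these $2^k+1$ vectors coincide. The strands between them form a narrower band that contradicts the first claim.
\end{proof}

\subsection{Cleaning a ring}

\begin{lemma}[Cleaning]\label{lem:clean}
Let $L$ be $\Cc$-rigid and let $C_1,\dots,C_r$, with $r\ge3D$, be an alternating sequence in $\Cc$. Let $A$ be a ring with $\partial_0A$ before $C_1$ and $\partial_1A$ beyond $C_r$, such that $L\cap A$ has at most $n$ components. Then there is a ring $A'\subseteq A$, containing $C_{D+1},\dots,C_{r-D}$ in its interior, such that $L\cap A'$ consists exactly of the passages of $L\cap A$.

Moreover, there are fewer than $K$ passages. If there are at least two, then cyclically consecutive passages lie on different paths of $L$.
\end{lemma}
\begin{proof}
Each visitor with both endpoints on $\partial_0A$ cuts off a disc from $A$. Inclusion of these discs makes the visitors a rooted forest, with the outermost visitors as roots. Call a visitor \emph{deep} if it meets $C_{K+1}$, and \emph{shallow} otherwise. The disc of a shallow visitor avoids $C_{K+1}$, so its descendants are shallow as well.

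First, every deep visitor has a child. Otherwise, enlarge its disc slightly and cut a tiny notch that severs the visitor at a point beyond $C_2$. This gives a band with one end on $\partial_0A$ and the other at the notch. It has two strands of the same path and spans two cycles, contradicting Lemma~\ref{lem:band}(1).

Second, there is no chain of $K$ deep visitors in which each except the last has the next as its only child. Otherwise, a slight enlargement of the region between the first and the last is a band with $K$ strands and both ends on $\partial_0A$. Its inner side has a point beyond $C_K$. A curve joining the ends separates this point from $\partial_1A$, so the curve also has a point beyond $C_K$. This contradicts Lemma~\ref{lem:band}(2).

From any visitor, descend in the forest for as long as the current visitor is deep and has exactly one child. We stop at a shallow visitor or at one with at least two children, and at most $K$ starting points lead to the same stop. All leaves are shallow, and there are more leaves than visitors with at least two children. Hence at least a $1/(2K)$ fraction of the visitors are shallow.

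Remove from $A$ slightly enlarged discs of the outermost shallow visitors. What remains is a ring containing $C_{K+1},\dots,C_r$ in its interior, and the other components of $L\cap A$ are unchanged. Repeat with the remaining cycles. After $\lceil2K\ln n\rceil+1$ rounds no visitor is left at $\partial_0$, and we have lost at most $D$ cycles. Doing the same at $\partial_1$ gives $A'$.

Consecutive passages of $A'$ form a band that spans $r-2D\ge K$ cycles. The last two assertions follow from Lemma~\ref{lem:band}.
\end{proof}

\begin{corollary}[Irrelevant arc rule]\label{cor:irr}
Let $C_1,\dots,C_{3D}$ be an alternating sequence with no terminal beyond $C_1$. If the instance has a solution, then it has one that avoids $C_{D+1}$.
\end{corollary}
\begin{proof}
Take a solution with the fewest arcs outside these cycles. It is rigid by Observation~\ref{obs:rigid}. Apply Lemma~\ref{lem:clean} to the ring between a curve running just before $C_1$ and a tiny circle inside a face beyond $C_{3D}$. Each component of the solution in this ring contains a vertex of $C_1$, and none is a passage.
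\end{proof}

\section{Rerouting in a ring}

In this section we prove a variant of the ring rerouting lemma of~\cite[Lemma~4.8]{CMPP}. Our proof takes minima and maxima of functions on faces, a device familiar from planar flows~\cite{KNK}.

Let $A$ be a ring, $\widetilde A$ its universal cover, and $\tau$ a generator of the deck group. The lift of $G$ divides $\widetilde A$ into \emph{cells}.

\begin{defin}
Let $m\ge1$ and let $w=(w_i)_{i\in\Z}$ be a sequence of signs with $w_{i+m}=w_i$. A \emph{$w$-potential} on $A$ is an integer function $\eta$ on the cells, with $\eta(\tau x)=\eta(x)+m$, such that:
\begin{enumerate}
\item if $x$ is the cell on the left of an arc and $y$ the cell on its right, then $\eta(x)=\eta(y)$, or $(\eta(x),\eta(y))=(i-1,i)$ with $w_i=+$, or $(\eta(x),\eta(y))=(i,i-1)$ with $w_i=-$;
\item the values on two cells around the same vertex differ by at most one.
\end{enumerate}
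\end{defin}

Both conditions are conjunctions of inequalities $\eta(y)\le u(\eta(x))$ with $u$ nondecreasing. Hence the pointwise minimum and maximum of two $w$-potentials are $w$-potentials. We may also add a multiple of $m$ to a $w$-potential.

Any $m\ge 1$ disjoint passages define a potential. Number their lifts $P_i$ in order, so that $\tau P_i=P_{i+m}$, and give the value $i$ to the cells between $P_i$ and $P_{i+1}$. The sign $w_i$ then records the direction of $P_i$, and we call $w$ the \emph{direction word} of the passages. If all passages have the same direction, we choose $\tau$ so that $w$ is constantly $+$.

\begin{observation}\label{obs:height}
Suppose that $A$ is clean for $L$, with $m\ge1$ passages in the same direction. Then every linkage $L'$ has exactly $m$ more passages in this direction than in the opposite one. The \emph{height} of $L'$, which rises by one at each positive crossing of $L'$ and falls by one at each negative crossing, is a $w$-potential for the constant word $+$.
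\end{observation}
\begin{proof}
The net number of passages is the number of sources minus the number of sinks on one side of $A$, so it does not depend on the linkage. The height is well defined up to a constant because $\widetilde A$ is simply connected and has no terminals. The two conditions hold because $L'$ consists of disjoint directed paths.
\end{proof}

\begin{lemma}[Rerouting in a ring]\label{lem:mix}
Let $A$ be clean for $L$, with $m\ge1$ passages, direction word $w$, and potential $\eta$. Let $M\subseteq A$ be a ring that separates the two sides of $A$, and let $\eta^*$ be a $w$-potential on $M$. Suppose that, for integers $a<b$, we have $\eta^*-\eta\le am$ on one boundary curve of $M$ and $\eta^*-\eta\ge bm$ on the other. Define
\[
\eta'=\max\bigl(\eta+am,\ \min(\eta^*,\ \eta+bm)\bigr)\quad\text{on }M,
\]
and extend $\eta'$ by $\eta+am$ and $\eta+bm$ on the respective sides.

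Then $\eta'$ is a $w$-potential on $A$. The passages of $L$ can be replaced by disjoint passages with the same pairs of endpoints that use only arcs across which $\eta'$ changes. Their potential agrees with $\eta'$ along the boundary of $A$.
\end{lemma}
\begin{proof}
On $M$, the function $\eta'$ is a $w$-potential by closure under minima and maxima. It equals $\eta+am$ and $\eta+bm$ on the two boundary curves, so the extension is a $w$-potential too.

Let $E_i$ consist of the arcs that separate the values $i-1$ and $i$. By condition~(2), the graphs $E_i$ are vertex-disjoint. By condition~(1), the arcs of $E_i$ around a vertex alternately enter and leave it. Also $\tau E_i=E_{i+m}$, so $E_i$ projects injectively to $A$ and is finite.

The graph $E_i$ meets the boundary in exactly two points: an endpoint of $P_{i-am}$ on one side and an endpoint of $P_{i-bm}$ on the other. Both are lifts of the same passage, so one point is an entrance and the other an exit. Therefore $E_i$ contains a directed path between them. Choose such paths for $i=1,\dots,m$ and project them to $A$.
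\end{proof}

\section{Decomposition}\label{sec:decomp}

\begin{defin}
A walk in $G^*$ is a \emph{bundle} if all its crossings have the same sign. It is a \emph{fan} if all arcs that it crosses are incident with one vertex. The \emph{width} of a walk is the least number of bundles and fans into which it can be divided.
\end{defin}

The width does not grow if we pass to a subwalk or delete a closed subwalk. A linkage crosses a fan without repeated edges at most twice.

\begin{observation}\label{obs:one}
A bundle or a fan crosses at most one cycle of an alternating sequence, and a bundle crosses it at most once.
\end{observation}
\begin{proof}
For fans this holds because the cycles are vertex-disjoint. A bundle can cross a directed cycle towards only one of its sides, hence at most once. If it crossed two cycles, it would cross two consecutive ones, both forwards or both backwards. These crossings would have opposite signs.
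\end{proof}

\begin{theorem}[Decomposition]\label{th:decomp}
In polynomial time one can either find an arc whose deletion does not change the answer, or compute the following.
\begin{enumerate}
\item Fewer than $4k$ pairwise disjoint \emph{tubes}. A tube is the closed region between the first and last cycles of an alternating sequence $C_1,\dots,C_r$ with $r\ge100D$. It contains no terminal, the root face is before $C_1$, and some terminal is beyond $C_r$. We write $\Cc$ for the family of all cycles in these sequences.
\item For each tube, two cycles $c,c'$ of $G^*$ separating $C_1$ from $C_r$. The cycle $c$ lies between $C_{10D}$ and $C_{30D}$, and $c'$ lies between $C_{r-30D}$ and $C_{r-10D}$. The ring $M$ between them is the \emph{middle} of the tube. We also fix a path $\mu$ of $G^*$ that runs across $M$ from $c$ to $c'$.
\item A subgraph $\Gamma$ of $G^*$, the \emph{skeleton}. It contains the faces of all terminals and all cycles $c,c'$, avoids the interiors of the middles, and becomes connected when the paths $\mu$ are added. It is divided into a small number of \emph{segments} that meet each other, the paths $\mu$, and the faces of terminals only at their ends. Each segment is a fan, or a bundle that crosses no arc of $\Cc$.
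\end{enumerate}
\end{theorem}
\begin{proof}
\emph{Layers.} Given a face $f$, put $X_0=\{f\}$. Let $X_j$ be the set of faces reachable from $X_{j-1}$ by a fan followed by a bundle. The crossings of the bundle must be positive for odd $j$ and negative for even $j$, and either walk may be trivial.

The set $X_j$ is connected in $G^*$. Hence a component $U$ of $G^*-X_j$, for $j\ge1$, has a connected complement and is bounded by a cycle of $G$. By the definition of $X_j$, this cycle is directed, with $U$ on its left for odd $j$ and on its right for even $j$. All faces around its vertices belong to $X_{j+1}$, so cycles of different levels are vertex-disjoint. Thus nested components of consecutive levels give an alternating sequence.

\emph{Tubes.} Grow the layers from the root face. Consider the nonempty sets $Z$ that occur as the set of terminals of some component. They form a laminar family, so there are fewer than $4k$ of them. Each occurs on an interval of levels $a,\dots,b$. If $b-a\ge100D$, let its cycles of levels $a+1,\dots,b$ define a tube.

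Tubes of nested sets are disjoint because their levels are. Tubes of disjoint sets lie in disjoint open discs, namely the discs bounded by their omitted first cycles.

\emph{The cycles $c$ and $c'$.} Take a face $f$ between $C_{20D}$ and $C_{20D+1}$, and grow layers $Y_0,Y_1,\dots$ from $f$. The faces of $Y_{3D+1}$ are reached by walks of width at most $6D+2$. By Observation~\ref{obs:one}, these walks stay between $C_{10D}$ and $C_{30D}$.

Suppose that the faces before $C_{10D}$ and the faces beyond $C_{30D}$ lie in the same component of $G^*-Y_{3D}$. This component contains all terminals. The cycles that separate it from $f$ at levels $3D,\dots,1$ satisfy Corollary~\ref{cor:irr}, and we return an irrelevant arc.

Otherwise, the boundary cycle of one component separates these two sets of faces. A closed dual walk running beside this cycle stays in $Y_{3D+1}$ and winds once around the tube. For each face on it, fix a walk from $f$ of width at most $6D+2$. Each of its edges $xy$ then gives a closed walk $f\to x\to y\to f$ of width $O(D)$. The winding numbers of these walks add up to one, so one of them is nonzero. Split that walk at repeated faces, always keeping a part with nonzero winding number. We obtain a cycle $c$ of width $O(D)$. The construction of $c'$ is symmetric.

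\emph{The skeleton.} For a terminal $t$, trace the layers back from its face to the root face. This gives a dual path $\gamma_t$ whose part in each $X_j\setminus X_{j-1}$ has width $O(1)$. For a set $Z\ni t$ that defines a tube, the parts with $a+30D<j\le b-30D$ lie in the interior of its middle. There are only $O(kD)$ other levels. So every subpath of $\gamma_t$ that avoids the interiors of the middles has width $O(kD)$.

Start with $\Gamma$ consisting of the faces of the terminals and the cycles $c,c'$. As long as possible, add a subpath of some $\gamma_t$ that avoids the interiors of the middles, joins two components of $\Gamma$, and has no inner vertex in $\Gamma$. Only $O(k)$ paths are added. At the end, two consecutive visits of $\gamma_t$ to $\Gamma$ lie in the same component or on the boundary of the same middle. Every $c$ is visited by some $\gamma_t$. Hence adding the paths $\mu$ makes $\Gamma$ connected.

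Finally, divide $\Gamma$ into bundles and fans, and subdivide further at branch points, faces of terminals, and ends of the paths $\mu$. By Observation~\ref{obs:one}, a bundle crosses fewer than $4k$ arcs of $\Cc$. Make each such dual edge a fan of its own. This gives $O(k^3D)$ segments.
\end{proof}

\section{Bundles and spirals}\label{sec:spirals}

Fix a decomposition. From now on, \emph{bundle} means a segment of the skeleton that is a bundle, oriented so that its crossings are positive. A \emph{piece} is a simple subcurve of a bundle. Let $x_\beta(L)$ be the number of crossings of a linkage $L$ with a piece $\beta$. Let $\cost(L)$ be the total number of crossings of $L$ with bundles.

We remove a tiny open disc, the \emph{hole}, from the root face. The terminals, the ends of the segments, and the hole are called \emph{marked}. The number of marked objects is small.

\begin{defin}
A \emph{spiral} of $L$ on a piece $\beta$ is a ring $S$ that contains nothing marked and satisfies the following.
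\begin{enumerate}
\item It is clean for $L$ and has $m$ passages, all in the same direction, with $1\le m\le k$.
\item The set $\beta\cap S$ is a single curve $\beta_S$ running from $\partial_0S$ to $\partial_1S$.
\item The \emph{length} $N_S=x_{\beta_S}(L)$ is at least $5m$.
\end{enumerate}
\end{defin}

\begin{lemma}[Finding spirals]\label{lem:findspirals}
Given a linkage $L$ and a piece $\beta$, one can compute in polynomial time a small number of spirals of $L$ on $\beta$ such that the curves $\beta_S$ are disjoint and contain all but a small number of the crossings of $L$ with $\beta$.
\end{lemma}
\begin{proof}
Number the crossings along $\beta$. A \emph{turn} is a subpath of $L$ from a crossing $i$ to the next crossing $\nu(i)$ on the same path. Every turn leaves $\beta$ on one fixed side and returns on the other. Cutting the sphere along $\beta$ gives a disc in which the turns are parallel chords. So $\nu$ is increasing. At most $k$ crossings start no turn, and at most $k$ end no turn. Hence $1\le|\nu(i)-i|\le k$.

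Call $i$ \emph{regular} if both $i$ and $i+1$ start turns and the region between these two turns contains nothing marked. These regions are disjoint, so only a small number of indices are not regular. For regular $i$, any other part of $L$ in the region would lead to a terminal there. So the interior of the region avoids $L$, and $\nu(i+1)=\nu(i)+1$.

Let $a,\dots,b-1$ be a maximal run of regular indices. Discard it if $b-a<10k$. Otherwise, $\nu(i)-i$ is constant for $a\le i\le b$; let $m$ be its absolute value. The rectangle between turns $a$ and $b$ has two sides on $\beta$, and they overlap in all but $O(k)$ of their crossings.

For a point $x$ of the overlap that is not on $G$, draw a curve in the rectangle from $x$ on one side to $x$ on the other, crossing exactly $m$ turns. This is a closed curve on the sphere. Draw two disjoint such curves, with $x$ near the two ends of the overlap. They bound a ring with nothing marked in it, which meets $\beta$ in one interval. Each boundary curve is crossed $m$ times by $L$, always in the same direction. So the ring is a spiral, and it covers all but $O(k)$ crossings of the run.
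\end{proof}

\begin{lemma}[Spirals cannot be shortcut]\label{lem:forced}
Let $L$ have minimum cost among the linkages with its pattern, and let $S$ be a spiral of $L$ with $m$ passages. Then every linkage $L'$ has exactly $m$ passages in $S$. They have the same direction as those of $L$, and together they cross $\beta_S$ more than $N_S-4m$ times.
\end{lemma}
\begin{proof}
By Observation~\ref{obs:height}, we can choose a set $W$ of $m$ passages of $L'$ directed like those of $L$. Let $x$ be the number of their crossings with $\beta_S$. Let $\eta$ and $\eta^*$ be the potentials of $L$ and $W$. Along each boundary curve, both are monotone and rise by $m$ per period. So $\delta=\eta^*-\eta$ varies by at most $m$ on each boundary curve. Along $\beta_S$, it changes by $x-N_S$.

Suppose that $x\le N_S-4m$. Then the values of $\delta$ on $\partial_0S$ exceed those on $\partial_1S$ by at least $2m$. So for some integer $a$ we have $\delta\le am$ on $\partial_1S$ and $\delta\ge(a+1)m$ on $\partial_0S$. Apply Lemma~\ref{lem:mix} with $M=A=S$. We obtain a potential $\eta'$ and a linkage with the pattern of $L$.

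Let $\sigma$ be a component of the intersection of a bundle with $S$. Its endpoints are on the boundary, since $S$ contains nothing marked. The linkage $L$ crosses $\sigma$ as many times as $\eta$ increases along it. The new linkage crosses it at most as many times as $\eta'$ increases. These two increases are equal if $\sigma$ returns to the same boundary curve. The second is smaller by $m$ if $\sigma$ runs from $\partial_0S$ to $\partial_1S$, as $\beta_S$ does.

No $\sigma$ runs from $\partial_1S$ to $\partial_0S$. Indeed, its lift would lie between two consecutive lifts of $\beta_S$. There the values of $\eta$ on $\partial_1S$ exceed those on $\partial_0S$ by at least $N_S-m>0$, whereas $\eta$ cannot decrease along $\sigma$. So the new linkage is cheaper than $L$, a contradiction. Hence $x>N_S-4m\ge m$.

It remains to exclude further passages. The lifts of $\beta_S$ cut $\widetilde S$ into squares, which we number in the direction of $\tau$. For a suitable $y$, the values of $\eta^*$ in square $j$ lie in $[y+jm,\,y+(j+1)m]$ on $\partial_0S$, and in this interval shifted by $x$ on $\partial_1S$. The function $\eta^*$ is constant along the left side of any lifted passage of $L'$. Since $x>m$, the endpoint of the passage on $\partial_1S$ lies in an earlier square than its endpoint on $\partial_0S$. All arcs cross the lifts of $\beta_S$ in the same direction. So all passages of $L'$ have the same direction, and by Observation~\ref{obs:height} there are exactly $m$.
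\end{proof}

Let $Q$ be a linkage of minimum cost over all patterns. It is computed in polynomial time as a minimum-cost flow with unit vertex capacities. Suppose that a solution exists. Among the solutions of minimum cost, let $L_0$ have the fewest arcs outside $\Cc$. Arcs of $\Cc$ cost nothing, so $L_0$ is $\Cc$-rigid by Observation~\ref{obs:rigid}.

\begin{corollary}\label{cor:close}
We have $\cost(L_0)\approx\cost(Q)$. Moreover, $x_\beta(L)\approx x_\beta(Q)$ for every piece $\beta$ and every linkage $L$ with $\cost(L)\le\cost(L_0)$.
\end{corollary}
\begin{proof}
Apply Lemmas~\ref{lem:findspirals} and~\ref{lem:forced} to the spirals of $L_0$ on all bundles. They show that $\cost(Q)$ is at least $\cost(L_0)$ minus a small number. This proves the first claim.

Applied to the spirals of $Q$, the same lemmas show that $x_\beta(L)$ is at least $x_\beta(Q)$ minus a small number, for every piece $\beta$. Use this for a small number of pieces covering the crossings outside a given $\beta$. Subtracting from $\cost(L)\approx\cost(Q)$ gives the matching upper bound for $\beta$.
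\end{proof}

\section{From coordinates to disjoint paths}

Let $\Sigma$ be the sphere without the terminals and the hole. Fix a point $o$ on the boundary of the hole. The fundamental group $\pi=\pi_1(\Sigma,o)$ is free of rank $2k$.

Let $L$ be a solution, and let $F$ be the free group on $g_1,\dots,g_k$. Along a loop, write $g_i$ for each positive crossing of the $i$-th path and $g_i^{-1}$ for each negative one. This defines a homomorphism $\varphi_L\colon\pi\to F$.

\begin{theorem}[Schrijver~\cite{Sch}]\label{th:sch}
Given a homomorphism $\varphi\colon\pi\to F$, one can in polynomial time either find a solution or correctly conclude that no solution $L$ has $\varphi_L=\varphi$.
\end{theorem}

Schrijver works with labellings of arcs, and the translation is as follows. Label the edges of a spanning tree of $G^*$ by $1$, and every other edge by the value of $\varphi$ on its fundamental cycle. A solution with $\varphi_L=\varphi$ induces a cohomologous labelling. If there is such a solution, his cohomology feasibility algorithm finds a cohomologous labelling by $1,g_1,\dots,g_k$ in which arcs with different generators share no vertex. The arcs labelled $g_i$ then contain a path from $s_i$ to $t_i$.

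In the universal cover of $\Sigma$, the paths of $L$ lift to disjoint lines. Let $T_L$ be the tree with a vertex for each component of their complement and an edge for each line. The group $\pi$ acts on $T_L$, and only the identity fixes an edge. For a loop $\gamma$, let $d_L(\gamma)$ be the distance in $T_L$ between the two ends of a lift of $\gamma$. It depends only on the homotopy class of $\gamma$, and it is at most the number of crossings of $\gamma$ with $L$.

\begin{defin}[coordinates]
Consider a tree drawn on the sphere outside the hole, whose leaves are $o$ and the terminals. Number the terminals in the order in which a tour around the tree from $o$ meets them. Let $\ell_j$ be the loop that follows the tree to the $j$-th terminal, circles it, and returns, and put $\lambda_j=\ell_1\cdots\ell_j$. The \emph{coordinates} of $L$ with respect to the tree are the $4k$ numbers $d_L(\ell_j)$ and $d_L(\lambda_j)$.
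\end{defin}

The loops $\ell_j$ form a basis of $\pi$. The following is the standard fact that normal coordinates determine a system of arcs.

\begin{lemma}\label{lem:normal}
Given the order of the terminals and the coordinates of a solution $L$, the words $\varphi_L(\ell_j)$ can be computed in time polynomial in $k$ and the coordinates.
\end{lemma}
\begin{proof}
Draw the loops so that they meet only at $o$, identifying $\lambda_1$ with $\ell_1$ and $\lambda_{2k}$ with the boundary. They cut $\Sigma$ into once-punctured monogons and triangles with sides $\lambda_{j-1},\ell_j,\lambda_j$. Deform $L$ by an isotopy so that it has the fewest crossings with these loops.

Now every arc of $L$ in a triangle joins two different sides. In a monogon, one arc ends at the puncture and the others are nested around it. The lifts of the regions are arranged as a tree, in which a lift of a path never backtracks. So it crosses each lifted loop at most once, and the numbers of crossings are exactly the coordinates. These numbers determine the arcs in every region. Draw them, and trace the paths from the terminals to label the crossings.
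\end{proof}

When we apply this procedure to an arbitrary vector of nonnegative integers, we discard the vector unless it describes $k$ curves joining the terminal pairs.

\section{Guessing direction words and winding numbers}\label{sec:guess}

Apply Lemma~\ref{lem:clean} to $L_0$ and a thin enlargement of each tube. Every component of $L_0$ in the enlargement contains a vertex, so there are at most $n$ of them. We obtain pairwise disjoint rings, one for each tube. Each such ring $A$ is clean for $L_0$, contains the middle $M$ in its interior, and has $m<K$ passages. The algorithm does not know these rings.

\subsection{Direction words}

\begin{lemma}\label{lem:words}
In time $D^{O(k)}\cdot n^{O(1)}$ one can list $D^{O(k)}$ candidates, one of which gives the number of passages of $L_0$ and their cyclic direction word for every tube.
\end{lemma}
\begin{proof}
In each ring $A$, draw a simple closed curve that goes around the ring and crosses each passage once. Call it the \emph{core}. The cores cut $\Sigma$ into regions, and they cut $L_0$ into $O(kK)$ arcs. Any two points of a region can be joined within it by a curve that crosses each of these arcs at most once.

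Choose a point on each core. In each region, connect the chosen points, the terminals, and $o$ (as far as they belong to the region) by a tree. To do so, add one such curve at a time and stop it when it first hits the part already drawn. The union of these trees is a tree that crosses each core once and crosses $L_0$ a small number of times. So $L_0$ has small coordinates with respect to it.

The terminals beyond a tube are consecutive around this tree, and the core is freely homotopic to the product of their loops $\ell_j$. By the last part of Lemma~\ref{lem:clean}, the word read along the core is cyclically reduced. It is therefore the cyclic reduction of the value of $\varphi_{L_0}$ on that product. Its signs form the direction word.

We can thus enumerate all $(2k)!$ orders of the terminals and all vectors of $4k$ small coordinates, and apply Lemma~\ref{lem:normal} to each. The tree itself is not needed.
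\end{proof}

\subsection{Winding numbers}

\begin{lemma}\label{lem:wind}
Given the direction words of $L_0$, one can compute, in time polynomial in $n$ and $D$, an integer $z$ for each tube with $m\ge1$ such that some solution $L$ has the following properties.
\begin{enumerate}
\item We have $\cost(L)\le\cost(L_0)$.
\item Every ring $A$ is clean for $L$, and its passages have the same endpoints as those of $L_0$.
\item In each tube with $m\ge1$, the increase of the potential of $L$ along $\mu$ is $\approx z$.
\end{enumerate}
\end{lemma}
\begin{proof}
Fix a tube with direction word $w$, and let $\eta$ be the potential of $L_0$ on $A$. We first compute a $w$-potential $\eta^*$ on $M$ such that $\delta=\eta^*-\eta$ varies by a small amount on $c$, and by a small amount on $c'$.

If $w$ is constant, let $\eta^*$ be the height of $Q$. It is a $w$-potential by Observation~\ref{obs:height}. Along a piece $\beta$, the function $\delta$ changes by $x_\beta(Q)-x_\beta(L_0)$, which is small by Corollary~\ref{cor:close}. Along a fan it varies by at most four. The cycles $c,c'$ consist of a small number of segments, so $\eta^*$ is as required.

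Suppose that $w$ contains both signs. A bundle in $A$ crosses consecutive lifts of passages with equal signs, hence fewer than $m$ of them. So $\eta$ varies by a small amount along one period of a lift of $c$, and likewise for $c'$. Fix one such period of each. For a suitable small $\Lambda$ and some integer $y$, a shift of $\eta$ by a multiple of $m$ takes values in $[-\Lambda,\Lambda]$ on the first and in $[y-\Lambda,y+\Lambda]$ on the second. The number $y$ and the values on a connected fundamental domain are polynomial in $n$ and $D$.

We try all $y$ and look for any $w$-potential $\eta^*$ within these bounds. There is one variable for each face in $M$, and the constraints have the form $\eta^*(x')\le u(\eta^*(x))$ with $u$ nondecreasing. To solve them, start with every variable at its upper bound and repeatedly lower the left side of a violated constraint. No variable ever drops below its value in a feasible assignment. So we find $\eta^*$ in polynomial time, and again $\delta$ is as required.

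Let $z$ be the increase of $\eta^*$ along $\mu$. Consider the two ranges of values of $\delta$, on $c$ and on $c'$. If they are at distance less than $3m$, keep the passages of $L_0$ and put $\eta'=\eta$. Otherwise, let $am<bm$ be the smallest and the largest multiple of $m$ in the gap between the ranges, and apply Lemma~\ref{lem:mix}. Then $\eta'-\eta^*$ is small on both $c$ and $c'$. In either case, the increase of $\eta'$ along $\mu$ is $\approx z$.

Doing this in all tubes gives a solution $L$ with property~(2). The skeleton avoids the interiors of the middles. So, among the arcs that it crosses in a ring $A$, the potential $\eta'$ changes exactly across those of $L_0$. Hence every arc of $L$ crossed by the skeleton belongs to $L_0$, which gives property~(1). Since $\cost(L)\ge\cost(Q)\approx\cost(L_0)$, the skeleton crosses only a small number of arcs of $L_0\setminus L$.

Finally, let $\eta_L$ be the potential of $L$ on $A$. It agrees with $\eta'$ along the boundary of $A$. From either end of $\mu$, a path in the skeleton leads to this boundary. Along that path, $\eta'-\eta_L$ changes only across arcs of $L_0\setminus L$. So $\eta'-\eta_L$ is small at both ends of $\mu$, and property~(3) follows.
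\end{proof}

\subsection{Adding up the estimates}

If an element of $\pi$ translates a line of $T_L$ by a positive amount, this line is its \emph{axis}. The first part of the next proof is a standard fact about groups acting on trees; see~\cite{CM}.

\begin{lemma}\label{lem:axes}
Let $v_0,\dots,v_p$ be vertices of $T_L$ and let $H\ge K$. Suppose that each step $i\in\{1,\dots,p\}$ is of one of two kinds.
\begin{itemize}
\item It is \emph{short}: $\dist(v_{i-1},v_i)\le H$.
\item It is \emph{long}: it comes with an integer $z_i$ and an element $u_i\in\pi$ that translates its axis by at most $K$. The vertices $v_{i-1}$ and $v_i$ are within distance $H$ of two vertices of the axis whose signed distance, in the direction of translation, is within $H$ of $z_i$.
\end{itemize}
Then $\dist(v_0,v_p)$ can be computed up to an additive error $O(p^2H)$ from the $u_i$ and $z_i$ alone, in polynomial time.
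\end{lemma}
\begin{proof}
Commuting elements of a free group are powers of a common element, so they have the same axis. Conversely, suppose that the axes of $u_i$ and $u_j$ share more than $2K$ edges. Invert one of them if necessary, so that both translate the common path in the same direction. Then $u_iu_j$ and $u_ju_i$ map its first edge to the same edge. Only the identity fixes an edge, so $u_i$ and $u_j$ commute.

Group the long steps into classes of commuting elements. In a class $I$, write the $u_i$ as powers of a common element and let $\varepsilon_i$ be the signs of the exponents. Put $z_I=\sum_{i\in I}\varepsilon_iz_i$. All this can be computed in polynomial time. We claim that $\sum_I|z_I|$ is the required estimate.

Form a walk from $v_0$ to $v_p$ that consists of one interval of the axis for each long step, and of connecting paths of total length at most $2pH$. Count with signs how often this walk traverses edges of the axis of a class $I$. The steps of $I$ contribute $z_I$, up to an error $pH$. The connecting paths and the other axes contribute $O(pH)$. In a tree, the signed count equals, up to sign, the number of edges that the axis shares with the path from $v_0$ to $v_p$. So that number is $|z_I|+O(pH)$.

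The axes cover all but $2pH$ edges of this path, and any two of them share at most $2K$ edges. Summing over the classes proves the claim.
\end{proof}

Choose a tree made of whole segments of $\Gamma$ and paths $\mu$ that connects the faces of the terminals. Attach $o$ and the terminals by curves inside their faces. We call the result the \emph{reference tree}.

\begin{theorem}\label{th:predict}
Given the direction words of $L_0$, one can compute, in time polynomial in $n$ and $D$, the coordinates of some solution with respect to the reference tree, up to a small error.
\end{theorem}
\begin{proof}
Let $L$ be the solution from Lemma~\ref{lem:wind}. Compute the spirals of $Q$ on all bundles by Lemma~\ref{lem:findspirals}. Each loop $\ell_j$ or $\lambda_j$ splits into a small number of curves of the kinds listed below. Lift the loop and map the dividing points to $T_L$. We verify the hypothesis of Lemma~\ref{lem:axes} with a small $H$.

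\emph{Short steps.} The following curves are crossed by $L$ a small number of times: fans, the curves near $o$ and the terminals, and paths $\mu$ in tubes with $m=0$. By Corollary~\ref{cor:close}, so are the pieces of bundles that remain outside the curves $\beta_S$.

\emph{A path $\mu$ in a tube with $m\ge1$.} There are terminals on both sides of $A$, so the lift of $\mu$ lies in a copy of $\widetilde A$. Each lifted passage lies on a lift of a path of $L$ and so determines an edge of $T_L$. Consecutive passages determine adjacent edges. These edges are distinct: for $m\ge2$ the passages belong to different paths, and for $m=1$ they are crossed in the same direction. The edges therefore form a line, which the deck transformation $\tau$ translates by $m$. As $A$ is clean, all cells of $\widetilde A$ map to this line, at the positions given by the potential. By Lemma~\ref{lem:wind}, the step is long, with element $\tau$ and number $\pm z$.

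\emph{A curve $\beta_S$ for a spiral $S$ of $Q$.} By Lemma~\ref{lem:forced}, $L$ has exactly $m\le k$ passages in $S$, all in the same direction. Visitors do not separate consecutive passages from each other. So, as before, the lifts of the passages form a line that the deck transformation of $\widetilde S$ translates by $m$. The lift of $\beta_S$ crosses more than $N_S-4m>0$ consecutive edges of this line. By Corollary~\ref{cor:close}, it has $\approx N_S$ crossings with $L$ in total, so only a small number of them are with visitors. The step is therefore long, with number $\pm N_S$.

In the last two cases, the sign depends on the direction in which the loop traverses the curve. The deck transformation is known to the algorithm as an element of $\pi$. It is the loop that follows $\ell_j$ or $\lambda_j$ to the step, goes once around $c$ or around the boundary of $S$, and returns the same way. Its word in the basis has polynomial length. Lemma~\ref{lem:axes} now gives every coordinate up to a small error.
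\end{proof}

\section{Summary: proof of the main result}

\begin{proof}[Proof of Theorem~\ref{th:main}]
Apply Theorem~\ref{th:decomp}. If it returns an irrelevant arc, delete the arc and start again. This happens at most $n$ times. Otherwise compute the minimum-cost linkage $Q$, and answer no if there is no linkage at all.

For each of the $D^{O(k)}$ candidates from Lemma~\ref{lem:words}, run the algorithm of Theorem~\ref{th:predict}. Discard the candidate if some step fails. Enumerate the $D^{O(k)}$ vectors that lie within the guaranteed error of the estimate. Turn each into a homomorphism by Lemma~\ref{lem:normal}, and apply Theorem~\ref{th:sch}.

Any solution found is valid. If a solution exists, then for the correct candidate one of the vectors consists of the coordinates of a solution, and Theorem~\ref{th:sch} finds a solution.

The running time is $D^{O(k)}\cdot n^{O(1)}$, where $D=O(4^k\log n)$. Since $k\log\log n\le k^2+(\log\log n)^2$, we have $D^{O(k)}\le2^{O(k^2)}\cdot n^{o(1)}$.
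\end{proof}

\section{Lower bound}\label{sec:lower}

The ETH~\cite{IPZ} implies that 3-SAT with $N$ variables cannot be solved in time $2^{o(N)}$. Given a formula without repeated clauses, split its variables into $q=\lceil\sqrt N\rceil$ groups of size at most $q$. We construct an equivalent planar instance with $\Theta(q)$ terminal pairs and size $2^{O(q)}$.

\subsection{Words}

Let $j$ be least such that $2^j-1\ge q\,2^{q+2}$. The terminal pairs are named $a_1,\dots,a_j$ and $b_1,\dots,b_q$. Define words over these letters by
\[
W_1=a_1,\qquad W_i=W_{i-1}^{-1}\,a_i\,W_{i-1}.
\]
The word $W_i$ is reduced and has length $2^i-1$. Say that a word has \emph{shape $1$} if it is $a_1$. Say that it has \emph{shape $i$} if it is
\[
U^{-1}a_{i-1}^{-1}U\ a_i\ V,
\]
where $|U|\le2^{i-2}-1$ and $V$ has shape $i-1$. Such a word has at most $2^i-1$ letters, and $W_i$ has shape $i$.

\begin{lemma}\label{lem:shape}
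If a word over $a_1^{\pm1},\dots,a_i^{\pm1}$ has shape $i$ and is conjugate to $a_i$ in the free group, then it is $W_i$, letter by letter.
\end{lemma}
\begin{proof}
We use induction on $i$; the case $i=1$ is trivial. Write the word as $X\,a_i\,V$ with $X=U^{-1}a_{i-1}^{-1}U$. Delete all letters $a_i^{\pm1}$ from $X$ and $V$ to obtain $X'$ and $V'$. Then $X'V'=1$ in the free group, so $V'$ is conjugate to $a_{i-1}$. It also has shape $i-1$, so $V'=W_{i-1}$ by induction. Hence $X'$ reduces to $W_{i-1}^{-1}$. Both $X$ and $V$ have at most $2^{i-1}-1$ letters. So nothing was deleted or cancelled.
\end{proof}

Write $W_j=W^{(1)}\cdots W^{(q)}$, where the factor $W^{(i)}$ has length $m_i\ge2^{q+2}$. The word $W_j$ consists of blocks $a_1^{-1}a_2^{\pm1}a_1$ separated by single letters. So each factor has at least $2^q$ letters with negative exponent.

The \emph{sign word} of a word is its sequence of exponents. Let $\mathcal U_i$ be the set of sign words that arise from inserting one letter $b_i$ anywhere into $W^{(i)}$. Insertions preceded by different numbers of negative letters give different sign words. Thus $2^q\le|\mathcal U_i|\le m_i+1$. Fix a surjection from $\mathcal U_i$ onto the truth assignments of the $i$-th group. Put $m=2^j-1+q$.

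\subsection{Construction}

A \emph{junction} is a grid with $h$ rows and $2h$ columns in which each edge is a pair of opposite arcs. We take $h=2^{O(q)}$ sufficiently large. Neighbouring junctions are joined by a column of \emph{ports}, attached to distinct boundary vertices in top-to-bottom order. A \emph{two-way port} is a pair of opposite arcs. A \emph{one-way port} is a single arc, of sign $+$ if it points right and $-$ if it points left. A solution uses at most one arc of each port.

Any order-preserving matching between vertices on the left and right sides of a junction can be realized by disjoint paths, with arbitrary directions. To see this, move the paths one by one to the top rows, and then back down.

\paragraph{Tests.} For $p\in\{+,-,*\}^m$, the \emph{test} for $p$ is the following column. For $i=1,\dots,m$, place a one-way port of the sign opposite to $p_i$ if $p_i\ne*$. Follow it by a two-way port if $i<m$. A sign word \emph{passes} the test if its letters can be assigned, in order, to distinct ports that allow their directions.

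\begin{claim}\label{cl:test}
A sign word $u$ of length $m$ passes the test for $p$ if and only if $u_i\ne p_i$ for some $i$ with $p_i\ne*$.
\end{claim}
\begin{proof}
If there is such an $i$, send $u_i$ through its one-way port and the other letters through the $m-1$ two-way ports. Otherwise, by induction on $i$, the letter $u_i$ can use no port earlier than the $i$-th two-way port. Then no port is left for $u_m$.
\end{proof}

Consider a clause, and a choice of words from $\mathcal U_i$ for the at most three groups that contain its variables. If the corresponding assignment falsifies the clause, create a test. Its word $p$ consists of $q$ blocks of lengths $m_i+1$, with the chosen words in their blocks and $*$ elsewhere. This gives $2^{O(q)}$ tests. The \emph{centre} of the graph is a horizontal chain of junctions with one test between each two neighbours.

\paragraph{Boxes.} To the right of the centre, stack $q$ \emph{boxes}, followed by one \emph{end junction}. Box $i$ consists of an inner and an outer junction. The inner one is joined to the centre by $m_i+1$ two-way ports. The outer one is joined to the end junction by $m_i$ two-way ports. Between the inner and the outer junction, place from top to bottom $m_i$ two-way ports, the sink of $b_i$, and $m_i$ more two-way ports. The sink is entered by an arc from the inner junction.

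To the left of the centre, place the mirror image of this structure, with the sources of the $b_i$ in place of their sinks.

\paragraph{Folds.} Select $2^j-1$ vertices, called \emph{outlets}, on the far side of each end junction. A \emph{fold} on an odd number of consecutive outlets joins the first to the last, the second to the last but one, and so on, by nested pairs of opposite arcs. It attaches a source to the middle outlet.

The left outlets form a single fold with the source of $a_j$. On the right we use the structure $R_j$, defined recursively. The structure $R_1$ is one outlet with an arc to the sink of $a_1$. From top to bottom, $R_i$ consists of a fold on $2^{i-1}-1$ outlets with the source of $a_{i-1}$, one outlet with an arc to the sink of $a_i$, and $R_{i-1}$.

The graph is planar, has size $2^{O(q)}$, and can be built in time $2^{O(q)}$. It has $k=j+q=\Theta(q)$ terminal pairs.

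\subsection{Correctness}

\begin{lemma}\label{lem:reduction}
The instance has a solution if and only if the formula is satisfiable.
\end{lemma}
\begin{proof}
Suppose that the formula has a satisfying assignment. Insert $b_i$ into $W^{(i)}$ so that the resulting word $Y_i$ encodes the values of group $i$. By Claim~\ref{cl:test}, the sign word of $Y=Y_1\cdots Y_q$ passes every test.

Route one strand for each letter of $Y$ through the centre, in order and in the direction given by its sign. In box $i$, connect the strand of $b_i$ to its terminal and lead the other strands above and below it. Continue these strands to the outlets, where they spell $W_j$. Each fold joins a letter to its inverse, and each terminal meets a strand with its own letter and the correct direction. So, for every letter, its strands form a path from its source to its sink, possibly together with cycles. Discarding the cycles gives a solution.

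Conversely, fix a solution. Along a vertical cut, read from the top, write the name of a path when it crosses rightwards and its inverse when it crosses leftwards. Two cuts with no terminal between them give the same element of the free group. If there are terminals between them, the same holds after deleting the letters of those terminals.

The word at the left outlets is conjugate to $a_j$, and the word at the right outlets has shape $j$. Only terminals of the $b_i$ lie between these cuts. By Lemma~\ref{lem:shape}, deleting the letters $b_i^{\pm1}$ from the right word leaves $W_j$. There are only $2^j-1$ outlets, so the right word is exactly $W_j$. The column between the right boxes and their end junction also has $2^j-1$ ports, and $W_j$ is reduced. So this column spells $W_j$ as well, and box $i$ has the word $W^{(i)}$ on its outer side.

Let $Y_i$ be the word on the inner side of this box. After deleting the letters $b_i^{\pm1}$, it reduces to $W^{(i)}$. Its exponent sum in $b_i$ is one, and it has at most $m_i+1$ letters. Hence $Y_i$ is $W^{(i)}$ with one letter $b_i$ inserted. The sign words of the $Y_i$ therefore encode a truth assignment.

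The word $Y=Y_1\cdots Y_q$ is reduced, and the word read at any test equals $Y$ in the free group. So $Y$ is a subsequence of that word, and its sign word passes every test. By Claim~\ref{cl:test}, the assignment falsifies no clause.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:lower}]
The instance has $k=\Theta(q)$ and $n=2^{O(q)}$. By Lemma~\ref{lem:reduction}, an algorithm with running time $2^{o(k^2)}\cdot n^{o(k)}$ would decide the formula in time $2^{o(q^2)}=2^{o(N)}$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AKKLST} I.~Adler, S.~G. Kolliopoulos, P.~K. Krause, D.~Lokshtanov, S.~Saurabh, and D.~M. Thilikos. Irrelevant vertices for the planar disjoint paths problem. \emph{J. Combin. Theory Ser. B}, 122:815--843, 2017.

\bibitem{AK} I.~Adler and P.~K. Krause. A lower bound for the tree-width of planar graphs with vital linkages. arXiv:1011.2136, 2010.

\bibitem{BS} J.~Baste and I.~Sau. The role of planarity in connectivity problems parameterized by treewidth. \emph{Theoret. Comput. Sci.}, 570:1--14, 2015.

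\bibitem{BM} D.~Byun and A.~Matsubayashi. A faster algorithm for fewer vertex-disjoint paths parameterized by treewidth. arXiv:2609.29294, 2026.

\bibitem{COO} K.~Cho, E.~Oh, and S.~Oh. Parameterized algorithm for the disjoint path problem on planar graphs: exponential in $k^2$ and linear in $n$. In \emph{SODA}, 2023.

\bibitem{COW} K.~Cho, E.~Oh, and S.~Wiederrecht. Linear-time FPT algorithm for surface disjoint paths via surface cutting. arXiv:2609.29324, 2026.

\bibitem{CM} M.~Culler and J.~W. Morgan. Group actions on $\mathbb R$-trees. \emph{Proc. London Math. Soc.}, 55:571--604, 1987.

\bibitem{CMPP} M.~Cygan, D.~Marx, M.~Pilipczuk, and M.~Pilipczuk. The planar directed $k$-vertex-disjoint paths problem is fixed-parameter tractable. In \emph{FOCS}, pages 197--206, 2013. Full version: arXiv:1304.4207.

\bibitem{DSS} G.~Ding, A.~Schrijver, and P.~D. Seymour. Disjoint paths in a planar graph---a general theorem. \emph{SIAM J. Discrete Math.}, 5(1):112--116, 1992.

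\bibitem{FHW} S.~Fortune, J.~Hopcroft, and J.~Wyllie. The directed subgraph homeomorphism problem. \emph{Theoret. Comput. Sci.}, 10:111--121, 1980.

\bibitem{IPZ} R.~Impagliazzo, R.~Paturi, and F.~Zane. Which problems have strongly exponential complexity? \emph{J. Comput. System Sci.}, 63:512--530, 2001.

\bibitem{KNK} S.~Khuller, J.~Naor, and P.~Klein. The lattice structure of flow in planar graphs. \emph{SIAM J. Discrete Math.}, 6:477--490, 1993.

\bibitem{LMPSZ} D.~Lokshtanov, P.~Misra, M.~Pilipczuk, S.~Saurabh, and M.~Zehavi. An exponential time parameterized algorithm for planar disjoint paths. In \emph{STOC}, 2020.

\bibitem{PSW} M.~Pilipczuk, G.~Stamoulis, and M.~W\l odarczyk. Planar disjoint shortest paths is fixed-parameter tractable. arXiv:2505.03353, 2025.

\bibitem{RS} N.~Robertson and P.~D. Seymour. Graph minors XIII: The disjoint paths problem. \emph{J. Combin. Theory Ser. B}, 63:65--110, 1995.

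\bibitem{Sch} A.~Schrijver. Finding $k$ disjoint paths in a directed planar graph. \emph{SIAM J. Comput.}, 23(4):780--788, 1994.

\bibitem{WZ} M.~W\l odarczyk and M.~Zehavi. Planar disjoint paths, treewidth, and kernels. In \emph{FOCS}, 2023.

\end{thebibliography}
\end{document}
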